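\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lmm}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Ex}[Th]{Example}
\newtheorem{CEx}[Th]{Counter-example}
\newtheorem{Q}[Th]{Question}
\newtheorem{Rq}[Th]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Orb}{\mathcal{Q}}
\newcommand{\Ord}{\mathcal{O}}
\newcommand{\Print}{\mathcal{P}}
\newcommand{\Ap}{\mathcal{A}}
\newcommand{\tA}{\tilde{A}_2}
\newcommand{\tC}{\tilde{C}_2}
\newcommand{\tG}{\tilde{G}_2}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
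\newcommand{\bs}{\backslash}

\title{Non-residually finite lattices in buildings\\ of type $\tG$ and $\tC$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Uniform lattices in the Bruhat--Tits building of a $p$-adic group are residually finite. Lattices in exotic buildings are expected not to be, but for irreducible buildings this was known only in a few examples of type $\tC$, found by computer. We construct non-residually finite lattices of type $\tG$. In each of the types $\tG$ and $\tC$, and for every prime power order $q\geq 23$, we obtain infinitely many quasi-isometry classes of such lattices. For $q\geq107$ they can be taken to have torsion and no non-trivial finite quotient.

The proof reglues a single vertex in an arithmetic quotient of a Bruhat--Tits building. It shows that every torsion-free uniform lattice in a product of two trees, preserving the factors, embeds in lattices of both types.
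\end{abstract}

\tableofcontents

\section{Introduction}

A theorem of Tits \cite{Tits81} allows one to recognise a Euclidean building of dimension two, among simply connected complexes, from the links of its vertices. The links do not tell \emph{which} building one is looking at, and groups acting on two buildings with the same links can be very different. This article is about one such difference, the existence of finite quotients. All our buildings are Euclidean, thick and locally finite.

\begin{Def}
A \textbf{lattice} in a building is a group acting on it faithfully, properly and cocompactly by automorphisms. The \textbf{finite residual} of a group is the intersection of its subgroups of finite index. The group is \textbf{residually finite} if this intersection is trivial.
\end{Def}

\begin{Ex}
A lattice in the Bruhat--Tits building of a simple $p$-adic group is virtually linear, hence residually finite by Malcev's theorem.
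\end{Ex}

\begin{CEx}
A product of two trees is a reducible building. Wise \cite{Wise} and Burger and Mozes \cite{BM} constructed lattices in such products that are not residually finite. Hughes \cite{Hug} gave examples that are not virtually torsion-free.
\end{CEx}

An irreducible building that is not a Bruhat--Tits building is called \emph{exotic}. Apart from trees, exotic buildings have dimension two, so their type is $\tA$, $\tC$ or $\tG$. Many lattices in exotic buildings of the first two types are known \cite{Ron,Kan86,CMSZ,Bar,Ess,Wit}. In type $\tG$ the only candidate we know of comes from Kantor's geometry for the Lyons group \cite{Kan81}.

Since the work of Kantor \cite{Kan86}, exotic lattices have been expected to have few finite quotients. In type $\tA$, Bader, Caprace and L\'ecureux \cite{BCL} proved that they are not linear and conjectured that they are virtually simple. Yet for a long time no lattice in an irreducible building was known to be non-residually finite. The first examples date from 2025. We say that a two-dimensional building has \emph{order} $q$ if each edge lies in $q+1$ chambers.

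\begin{Th}[Titz Mite, Witzel \cite{TMW}]
There are buildings of type $\tC$, of order $2$ and of order $3$, that admit non-residually finite lattices.
\end{Th}

These examples are finite in number. They come from a computer search, which completes a small square complex with non-residually finite fundamental group into a quotient of a building. As far as we know, both parts of the following question have remained open.

\begin{Q}\label{Q:main}
\emph{Is there a non-residually finite lattice of type $\tG$? Are there infinitely many irreducible buildings with a non-residually finite lattice?}
\end{Q}

Our first result answers them.

\begin{Th}\label{Th:lattices}
Let $q$ be a prime power, and fix one of the types $\tG$ and $\tC$.
\begin{enumerate}
\item If $q\geq23$, there are infinitely many pairwise non-quasi-isometric, non-residually finite lattices in buildings of this type and of order $q$.
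\item If $q\geq107$, these lattices can be chosen to contain an element of order $q+1$ and to have no proper subgroup of finite index. In particular they are not virtually torsion-free.
\end{enumerate}
\end{Th}

\begin{Rq}
These lattices have property (T), see \cite{Opp}. By the normal subgroup theorem in the preprint \cite{LW} of L\'ecureux and Witzel, a non-trivial normal subgroup of a lattice in an irreducible two-dimensional building has finite index. Combined with it, the second item yields infinitely many quasi-isometry classes of \emph{simple} CAT(0) groups with property (T). None of our proofs uses \cite{Opp} or \cite{LW}.
\end{Rq}

Behind Theorem~\ref{Th:lattices} is an embedding result, which is our main theorem. Directed complete square complexes are defined in Section~\ref{sec:CSC}. Their universal covers are products of two trees.

\begin{Th}\label{Th:embedding}
Let $\bK$ be a finite extension of $\bQ_p$ with residue field $\bF_q$, and let $\X$ be the Bruhat--Tits building of the split group $G_2$ or $SO_5$ over $\bK$. Let $Y$ be a connected directed complete square complex with $m$ squares, where $4m\leq q+1$. For every $R>0$ there are a building $\Y$ and a lattice $\Gamma'$ in $\Y$ such that
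\begin{itemize}
\item $\Y$ has the same type, order and vertex links as $\X$, and some ball of radius $R$ in $\Y$ is isometric to a ball of radius $R$ in $\X$;
\item there are an injective homomorphism $\rho:\pi_1(Y)\to\Gamma'$ and a $\rho$-equivariant isometric embedding $\widetilde Y\to\Y$, the squares of $Y$ being metrised as copies of a suitable rectangle.
\end{itemize}
\end{Th}

We comment on the hypotheses. Asking $Y$ to be directed costs nothing. If $\Pi\leq\mathrm{Aut}(T_1)\times\mathrm{Aut}(T_2)$ is any torsion-free lattice in a product of trees, then the barycentric subdivisions of the two trees have invariant orientations, and the quotient of their product by $\Pi$ is a directed complete square complex. So $\Pi$ embeds in lattices of both types for all large $q$.

The restriction on the type is essential to the method. We need two orthogonal families of walls, and there are none in type $\tA$. We prove nothing about that case. The bounds $23$ and $107$ only reflect the size of the square complexes we use.

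\paragraph{Sketch of the proof.}
Our argument loosely resembles the one by which Escalier \cite{Esc} proved the local-to-global rigidity of lattices in $SL_n(\bK)$. She encodes the vertices of the building by the \emph{prints} they leave on one distinguished orbit. She carries these prints to a second space by an \emph{atlas} with transition maps in a prescribed group, and completes that space into a \emph{replica} of the building. A local-to-global theorem then identifies the replica with the building. We borrow her terminology, but our replica preserves only the links. At that scale the replica is still a building, and it need not be the original one.

We start from an arithmetic lattice $\Gamma$ in $\X$ and a vertex $z$ whose link is the complete bipartite graph $K_{n,n}$, with $n=q+1$. We arrange that the stabiliser of $z$ is $\bZ/n\bZ$, acting simply transitively on both sides of the link. A chamber touching the orbit $\Gamma z$ then has a print in $\bZ/n\bZ$. In the quotient by $\Gamma$ we cut out a neighbourhood of $z$ and glue it back after permuting the prints. \emph{Any} permutation produces the quotient of a building.

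The vertex $z$ lies in a product of two trees $T\times T\subset\X$. We send the squares of $Y$ to rectangles of $T\times T$ that meet $\Gamma z$ only at their corners, in such a way that distinct corners of $Y$ have distinct prints. This gives an atlas on $Y$ minus its vertices. Since a corner is determined by its print, a single permutation makes the atlas extend over all the vertices at once.

The idea of placing a non-residually finite square complex inside the quotient of a building is due to Titz Mite and Witzel \cite{TMW}. Surgeries on buildings of type $\tA$ were used by Barr\'e and Pichot \cite{BP}, and permuting the chambers at a vertex with cyclic stabiliser is familiar from Singer lattices \cite{Ron,Ess,Wit}.

\paragraph{Organization of the paper.}
Section~\ref{sec:framework} collects what we need on buildings, orbihedra and square complexes. In Section~\ref{sec:arith} we construct the arithmetic lattice. Prints and the replica are defined in Section~\ref{sec:prints}. We prove Theorem~\ref{Th:embedding} in Section~\ref{sec:embedding} and Theorem~\ref{Th:lattices} in Section~\ref{sec:application}.

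\section{Framework}\label{sec:framework}

\subsection{Buildings of dimension two}

A chamber of a building of type $\tC$ is a Euclidean triangle with angles $(\frac\pi2,\frac\pi4,\frac\pi4)$. In type $\tG$ the angles are $(\frac\pi2,\frac\pi3,\frac\pi6)$. We call a vertex \emph{right} if the chambers have angle $\pi/2$ there. In a building of order $q$, the link of a right vertex is $K_{q+1,q+1}$.

\begin{Th}[Tits \cite{Tits81}, see also \cite{CL}]\label{Th:Tits}
Let $\Y$ be a CAT(0) complex made of copies of one of these two triangles, glued along edges by type-preserving isometries. Assume that the link of each vertex of angle $\pi/d$ is a thick generalised $d$-gon. Then $\Y$ is a building of the corresponding type.
\end{Th}

Two further results will serve to tell buildings and lattices apart.

\begin{Th}[Kramer, Weiss \cite{KW}]\label{Th:KW}
Two quasi-isometric irreducible buildings of dimension at least two are isometric after rescaling, hence isomorphic.
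\end{Th}

\begin{Lmm}\label{Lmm:BTRF}
Let $\X$ be as in Theorem~\ref{Th:embedding}. Every lattice in $\X$ is residually finite.
\end{Lmm}

\begin{proof}
Let $G$ be the split group $G_2$ or $SO_5$. An automorphism of $\X$ is determined by its action on the spherical building at infinity. As $\bK$ has characteristic zero, the automorphism group of the latter is $G(\bK)\rtimes\mathrm{Aut}(\bK)$, see \cite[\S5]{Tits74}. The group $\mathrm{Aut}(\bK)$ is finite. So a lattice is finitely generated and virtually linear, and Malcev's theorem applies.
\end{proof}

\subsection{Orbihedra and atlases}

Let $U$ be an open subset of a locally finite piecewise Euclidean complex, and let a discrete group $L$ act properly on $U$ by isometries preserving the cells. We write $[L\bs U]$ for the quotient \emph{orbihedron}, which remembers the stabilisers. General orbihedra are obtained by gluing such quotients along open subsets. Formally they are groupoids of local isometries, and we refer to \cite[Chapter III.$\mathcal{G}$]{BH} for this theory. We will only glue along open sets on which the actions are free, where an orbihedron is an ordinary space.

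By a \emph{local isometry} we mean a map that preserves distances near each point. It need not be open.

\begin{Def}
An \textbf{atlas} from a metric space $W$ to $[L\bs U]$ consists of an open cover $(W_i)$ of $W$, local isometries $\varphi_i:W_i\to U$, and locally constant maps $g_{ij}:W_i\cap W_j\to L$ such that $\varphi_i=g_{ij}\varphi_j$ and $g_{ij}g_{jk}=g_{ik}$.
\end{Def}

Where $L$ acts freely, the transition maps $g_{ij}$ are determined by the charts, and an atlas amounts to a local isometry to the space $L\bs U$. Hence, if two orbihedra are glued along such a region, atlases to the two pieces combine into an atlas to their union as soon as they induce the same map on the overlap.

\begin{Th}[Gromov, Haefliger {\cite[III.$\mathcal{C}$.4.17 and III.$\mathcal{G}$.2.15]{BH}}]\label{Th:dev}
A compact connected orbihedron whose local models are locally CAT(0) is isomorphic to $[\Gamma'\bs\Y]$, for a proper cocompact isometric action of a group $\Gamma'$ on a CAT(0) space $\Y$. The group $\Gamma'$ is the fundamental group of the orbihedron.
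\end{Th}

\begin{Lmm}\label{Lmm:develop}
Let $\Y$ be CAT(0), and let $W$ be a connected space whose universal cover $\widetilde W$ is geodesic. An atlas from $W$ to $[\Gamma'\bs\Y]$ induces a homomorphism $\rho:\pi_1(W)\to\Gamma'$ and a $\rho$-equivariant isometric embedding $\widetilde W\to\Y$, unique up to the action of $\Gamma'$. The homomorphism $\rho$ is injective.
\end{Lmm}

\begin{proof}
The transition maps define a principal $\Gamma'$-covering of $W$, on which the charts define an equivariant local isometry to $\Y$. Lifting $\widetilde W\to W$ to this covering gives $\rho$ and a $\rho$-equivariant local isometry $\widetilde W\to\Y$. Two lifts differ by an element of $\Gamma'$. This map sends geodesics to local geodesics, which are geodesics since $\Y$ is CAT(0). So it preserves distances. As $\pi_1(W)$ acts freely on $\widetilde W$, the homomorphism $\rho$ is injective.
\end{proof}

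We call this embedding the \emph{developing map} of the atlas.

\subsection{Complete square complexes}\label{sec:CSC}

\begin{Def}
A \textbf{directed complete square complex} is a finite square complex whose edges are oriented and divided into \emph{horizontal} and \emph{vertical} ones, such that
\begin{itemize}
\item each square has two horizontal sides oriented from left to right and two vertical sides oriented from bottom to top;
\item at each vertex there are half-edges of both kinds, and each pair formed by a horizontal and a vertical half-edge spans exactly one corner of a square.
\end{itemize}
\end{Def}

We do not require the complex to be connected. The universal cover of each component is a product of two trees \cite{Wise}.

\begin{Ex}\label{Ex:Aleshin}
Let $Y_0$ have one vertex, horizontal loops $x,y$, vertical loops $v_1,v_2,v_3$, and six squares given by
\begin{equation}\label{eq:Aleshin}
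\begin{aligned}
v_1x&=yv_3, &\qquad v_2x&=yv_2, &\qquad v_3x&=xv_1,\\
v_1y&=xv_2, & v_2y&=xv_3, & v_3y&=yv_1.
\end{aligned}
\end{equation}
This is the directed complete square complex associated with the Aleshin automaton \cite{GM}. If $v$ is a word in the $v_i^{\pm1}$ and $u$ is a positive word in $x,y$, the relations rewrite $vu$ as $u'v'$, with $u'$ positive of the same length as $u$ and $v'$ vertical. The rule $v\cdot u=u'$ is an action of the free group on $v_1,v_2,v_3$, and this action is faithful \cite{VV}. Bondarenko and Kivva \cite{BK} proved that the complex of a bireversible automaton on two letters generating an infinite group has non-residually finite fundamental group. Thus $\pi_1(Y_0)$ is not residually finite.
\end{Ex}

The next notion prescribes how the links of a square complex will sit in $K_{n,n}$.

\begin{Def}
Let $\xi$ be a map from the half-edges of $Y$ to $\bZ/n\bZ$. If a corner $\kappa$ is spanned by the horizontal half-edge $e$ and the vertical half-edge $e'$, put $\xi(\kappa)=\xi(e)-\xi(e')$. We call $\xi$ a \textbf{marking} if distinct corners of $Y$ receive distinct values.
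\end{Def}

By completeness, a marking is injective on the horizontal half-edges at any given vertex, and likewise on the vertical ones.

\begin{Lmm}\label{Lmm:marking}
If $Y$ has $m$ squares and $n\geq4m$, then $Y$ has a marking in $\bZ/n\bZ$.
\end{Lmm}

\begin{proof}
Order the vertices. Consider one with $d$ horizontal and $d'$ vertical half-edges, and let $b$ be the number of corners at the preceding vertices. Give its horizontal half-edges the values $b,\dots,b+d-1$, and its vertical ones the values $0,-d,\dots,-(d'-1)d$. Its corners receive the values $b,\dots,b+dd'-1$, once each. Altogether the corners of $Y$ receive the values $0,\dots,4m-1$.
\end{proof}

\section{A product of trees in an arithmetic quotient}\label{sec:arith}

Let $\bK$, $q$ and $\X$ be as in Theorem~\ref{Th:embedding}, and put $n=q+1\geq4$. We look for a lattice in $\X$ and a right vertex with cyclic stabiliser, whose orbit meets some product of trees in a \emph{product} set. The outcome is recorded in Hypothesis (H) at the end of the section, and nothing else from this section is used later.

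\subsection{The algebraic groups}

Let $\zeta$ be a primitive $n$-th root of unity. Then $\bK(\zeta)$ is the unramified quadratic extension of $\bK$, and the conjugate of $\zeta$ is $\zeta^q=\zeta^{-1}$. By Krasner's lemma, $\bK$ contains a dense totally real number field $k$. Enlarging $k$, we assume that it contains $\zeta+\zeta^{-1}$. Let $\fp$ be the place of $k$ given by the inclusion in $\bK$.

Consider the quaternion algebra
\[
D=k(\zeta)\oplus k(\zeta)\mathbf{j},\qquad \mathbf{j}^2=-1,\qquad \mathbf{j}\zeta=\zeta^{-1}\mathbf{j}.
\]
Its reduced norm $N$ is positive definite at every real place. Since $-1$ is a norm from $\bK(\zeta)$, we have $D_\bK\simeq M_2(\bK)$. So $D_\bK^\times$ acts on the $n$-regular tree $T$ of $PGL_2(\bK)$.

Put $w=1+\zeta$. As $w/\bar w=\zeta$, the class of $w$ in $D^\times/k^\times$ has order $n$. For the same reason its reduction generates $\bF_{q^2}^\times/\bF_q^\times$. The ring of integers of $\bK(\zeta)\simeq\bK^2$ defines a vertex $o$ of $T$, whose neighbours are the $\bF_q$-lines of $\bF_{q^2}$. Therefore $w$ fixes $o$ and permutes its $n$ neighbours cyclically.

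Let $c\in k$ be totally positive. We define a vector space $V=V_0\oplus D$ and a $k$-group $G$ acting on it.
\begin{itemize}
\item In type $\tC$, take $V_0=k\subset D$, and let $G$ be the special orthogonal group of the form $N(x)+cN(y)$.
\item In type $\tG$, take $V_0=D$, and let $G$ be the automorphism group of the octonion product $(x,y)(x',y')=(xx'-c\,\overline{y'}y,\ y'x+y\overline{x'})$.
\end{itemize}
In both cases $G$ preserves $N(x)+cN(y)$, so it is compact at all real places. It is split over $\bK$, with building $\X$. The formula
\begin{equation}\label{eq:action}
(g_1,g_2)\cdot(x,y)=(g_1xg_1^{-1},\ g_2yg_1^{-1})
\end{equation}
embeds in $G$ the group $H$ of pairs $(g_1,g_2)$ of invertible quaternions with $N(g_1)=N(g_2)$, taken modulo common scalars. This is the usual subgroup $SO_4$ of $SO_5$ or of $G_2$ (see \cite[\S2.1]{SV} for the latter). The element
\[
a=(w,w)\in H(k)
\]
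has order $n$, and we put $A=\langle a\rangle$.

\begin{Lmm}\label{Lmm:product}
For a suitable $c$, and suitable edge lengths in the two factors, there is an $H(\bK)$-equivariant isometric embedding $T\times T\to\X$ that sends $(o,o)$ to a right vertex.
\end{Lmm}

\begin{proof}
Take first $c=1$. Let $S$ be a maximal torus of $H$ split over $\bK$. It is also maximal in $G$. The roots of $H$ are $\pm\alpha,\pm\beta$ with $\alpha\perp\beta$. In both root systems, every other root of $G$ has the form $(i\alpha+j\beta)/2$ with $i$ and $j$ odd. Let $\Ap\subset\X$ be the apartment of $S$, with origin at a special vertex. Its walls are the lines on which some root takes an integer value.

We use the construction of the building from the valued root datum \cite[\S7]{BT}. Restricting the valuation to $H$ identifies $\Ap$ with the apartment of $S$ in $T\times T$. The normaliser of $S$ in $H(\bK)$ acts in the same way on both, and an element of a root group of $H$ fixes the same half-plane in both. The stabiliser in $H(\bK)$ of a point $x\in\Ap\subset T\times T$ is generated by elements of these two kinds, so it also fixes $x$ in $\X$. Hence $hx\mapsto hx$ is a well defined equivariant map $\iota:T\times T\to\X$. It is isometric, since any two points of $T\times T$ lie in a translate of $\Ap$.

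The vertices of $T\times T$ in $\Ap$ are the points where $\alpha$ and $\beta$ are integers. At such a point, the other roots are all integers if $\alpha+\beta$ is even, and none of them is if $\alpha+\beta$ is odd. So the point is a right vertex of $\X$ exactly when $\alpha+\beta$ is odd. It follows that if $t\in T$ is a vertex at odd distance from $o$, then one of $\iota(o,o)$ and $\iota(o,t)$ is right.

If $\iota(o,o)$ is right, we are done. Otherwise let $c\in k$ be a totally positive uniformiser at $\fp$, and choose $g\in D_\bK$ with $N(g)=c$. The map $(x,y)\mapsto(x,gy)$ is an isomorphism over $\bK$ from the structure with parameter $c$ to the one with parameter $1$. It conjugates $(g_1,g_2)$ to $(g_1,gg_2g^{-1})$. Through this isomorphism, $(t_1,t_2)\mapsto\iota(t_1,gt_2)$ is an equivariant embedding for the parameter $c$. Since $go$ is at odd distance from $o$, it sends $(o,o)$ to a right vertex.
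\end{proof}

We fix such a $c$, regard $T\times T$ as a subset of $\X$, and put $z=(o,o)$.

\subsection{The lattices}

Let $\mathfrak{o}$ be the ring of elements of $k$ that are integral at all finite places $\nu\neq\fp$. The order $\Ord=\mathfrak{o}[\zeta]\oplus\mathfrak{o}[\zeta]\mathbf{j}$ is normalised by $w$, because $w\mathbf{j}w^{-1}=\zeta\mathbf{j}$. Let $\Delta$ be the stabiliser in $G(k)$ of $M=(V_0\cap\Ord)\oplus\Ord$. Choose an odd prime $\ell\neq p$ and one place $\fl$ of $k$ above $\ell$. For $r\geq1$ put
\[
F_r=\{g\in\Ord\ :\ N(g)=1,\ g\in1+\ell^r\Ord_\fl\}.
\]
The groups $G$ and $SL_1(D)$ are compact at all Archimedean places. Hence $\Delta$ is discrete and cocompact in $G(\bK)$, and $F_r$ is discrete and cocompact in $SL_2(\bK)$, see \cite[\S5.4]{PR}. The only root of unity congruent to $1$ modulo $\ell$ at a place above $\ell$ is $1$. So $F_r$ is torsion-free and acts freely on $T$. It is normalised by $w$, and \eqref{eq:action} embeds $(F_r\times F_r)\rtimes A$ in $\Delta$.

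A subgroup is \emph{separable} if it is an intersection of subgroups of finite index.

\begin{Lmm}\label{Lmm:separable}
The subgroup $(F_r\times F_r)\rtimes A$ is separable in $\Delta$.
\end{Lmm}

\begin{proof}
Give $\Delta$ the topology induced by the profinite group $\prod_{\nu\neq\fp}GL(M_\nu)$. Closed subgroups are separable and $A$ is finite, so it suffices to show that $F_r\times F_r$ is closed.

Let $\delta\in\Delta$ be the limit of a sequence in $F_r\times F_r$. After extraction, the sequence converges for each $\nu\neq\fp$ to a pair $(g_{1,\nu},g_{2,\nu})$ of elements of norm one in $\Ord_\nu$, and this pair acts on $V_\nu$ as $\delta$ does. In particular $\delta$ preserves the second summand $D$ of $V$. Its restriction to this summand is an element of $\mathrm{End}_k(D)=D\otimes_kD^{\mathrm{op}}$ that becomes the pure tensor $g_{2,\nu}\otimes\bar g_{1,\nu}$ over $k_\nu$. The rank of a tensor does not change under field extension. So this restriction equals $g_2\otimes\bar g_1$ for some $g_1,g_2\in D$, and
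\[
g_1=\lambda_\nu\, g_{1,\nu},\qquad g_2=\lambda_\nu^{-1}g_{2,\nu}\qquad\text{with }\lambda_\nu\in k_\nu^\times.
\]
Thus $N(g_1)=\lambda_\nu^2$ is a square at almost every place, hence a square in $k$. Rescaling, we may assume that $N(g_1)=1$, so that every $\lambda_\nu$ is $\pm1$. Changing the signs of $g_1$ and $g_2$ if needed, we also get $\lambda_\fl=1$. Now $g_1$ and $g_2$ have norm one, lie in every $\Ord_\nu$, and satisfy the congruence at $\fl$. They belong to $F_r$, and $\delta=(g_1,g_2)$ since this equality holds over $k_\fl$.
\end{proof}

\begin{Lmm}\label{Lmm:nocut}
For $r$ large, the topological graph $F_r\bs T$ remains connected when the image of $o$ is removed.
\end{Lmm}

\begin{proof}
Write $E_r=F_r\bs T$. The groups $F_r$ are normal in $F_1$ and have trivial intersection, so the girth of $E_r$ tends to infinity. The group $F_1/F_r$ acts freely on $E_r$. Let $\Omega$ be the orbit of the image of $o$, and assume that its points are cut points.

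Choose $\omega\in\Omega$ and a component $C$ of $E_r\setminus\{\omega\}$ so that $C$ has as few edges as possible. Then $C$ contains no point $\omega'$ of $\Omega$. Otherwise the connected set $E_r\setminus C$ would lie in one component of $E_r\setminus\{\omega'\}$, and any other component would be smaller than $C$. So $C$ is a component of $E_r\setminus\Omega$ whose boundary is $\{\omega\}$. An element of $F_1/F_r$ preserving $C$ fixes $\omega$ and is trivial. Hence $C$ injects into $E_1$.

The finite graph $C\cup\{\omega\}$ has at most one leaf, so it contains a cycle. The length of this cycle is at most the number of edges of $E_1$, which is impossible for large $r$.
\end{proof}

Now fix $R>0$. Choose $F=F_r$ with $r$ so large that Lemma~\ref{Lmm:nocut} applies and that some point of $T\times T$ is at distance greater than $R$ from $Fo\times Fo$. This is possible because the girth tends to infinity. Put $\Lambda=(F\times F)\rtimes A$. This group preserves the types in $\X$. Indeed $SL_2(\bK)^2$ has no proper subgroup of finite index, and $a$ fixes $z$ and preserves both sides of its link.

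We use separability in the manner of Scott \cite{Sco}. Since $\Lambda$ is cocompact on $T\times T$ and $\Delta$ acts properly, the set of $\gamma\in\Delta$ with $d(\gamma z,T\times T)\leq R$ is a finite union of cosets $\Lambda\gamma$. By Lemma~\ref{Lmm:separable}, there is a type-preserving subgroup $\Gamma$ of finite index in $\Delta$ that contains $\Lambda$ and meets none of the other cosets. In other words,
\[
\gamma\in\Gamma\quad\text{and}\quad d(\gamma z,T\times T)\leq R\qquad\Longrightarrow\qquad\gamma\in\Lambda.
\]
This implication gives items 3 and 5 below. The other items have already been proved.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Hypothesis (H)}
\begin{enumerate}
\item $T\times T$ is isometrically embedded in $\X$, and $z=(o,o)$ is a right vertex. The automorphism $w$ of $T$ has order $n$, fixes $o$ and permutes its neighbours cyclically. It normalises a group $F$ acting freely and cocompactly on $T$.
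\item $\Gamma\leq G(\bK)$ is a type-preserving lattice in $\X$. It contains $\Lambda=(F\times F)\rtimes A$, which preserves $T\times T$. Here $A$ is generated by $a=(w,w)$ and has order $n$.
\item The stabiliser of $z$ in $\Gamma$ is $A$, and $\Gamma z\cap(T\times T)=Fo\times Fo$.
\item The complement of the image of $o$ in $F\bs T$ is connected.
\item Some point of $\X$ is at distance greater than $R$ from $\Gamma z$.
\end{enumerate}}}

\section{Regluing chambers along their prints}\label{sec:prints}

From now on we assume (H). We first describe the chambers around $\Gamma z$ by their prints, and then use this description to modify the quotient of $\X$.

\subsection{Prints of chambers}

Number the half-edges of $T$ at $o$ by $\bZ/n\bZ$, so that $w$ adds $1$. Since $F$ acts freely, this extends to an $F$-invariant numbering of the half-edges at all the vertices of $Fo$. We call it the \emph{index}. As $w$ normalises $F$, it adds $1$ to every index.

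The link of $z$ in $T\times T$ is $K_{n,n}$, so it is the whole link of $z$ in $\X$. A direction along the first factor is called \emph{horizontal}, and one along the second \emph{vertical}. A chamber at $z$ is given by a pair $(i,j)$ of indices, one horizontal and one vertical, and $a$ sends it to $(i+1,j+1)$.

\begin{Def}\label{Def:print}
Let $C$ be a chamber whose right vertex is $\gamma z$, with $\gamma\in\Gamma$, and write $\gamma^{-1}C=(i,j)$. The \textbf{print} of $C$ is $\Print(C)=i-j\in\bZ/n\bZ$.
\end{Def}

This does not depend on $\gamma$, because the stabiliser of $z$ is $A$.

\begin{Lmm}\label{Lmm:print}
Two chambers with a vertex in $\Gamma z$ lie in the same $\Gamma$-orbit if and only if they have the same print. At any point of $Fo\times Fo$, the chamber spanned by a horizontal half-edge of index $i$ and a vertical half-edge of index $j$ has print $i-j$.
\end{Lmm}

\begin{proof}
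The orbits of $A$ on the pairs $(i,j)$ are the level sets of $i-j$, which gives the first claim. For the second, move the point to $z$ by an element of $F\times F$. This preserves the indices.
\end{proof}

\subsection{The replica}\label{sec:replica}

Let $B$ be the open ball of radius $\varepsilon$ about $z$. We take $\varepsilon$ so small that $B$ is a cone over the link and is disjoint from $\gamma B$ for all $\gamma\in\Gamma\setminus A$. The group $A$ acts freely on $B\setminus\{z\}$. By Lemma~\ref{Lmm:print}, the quotient is a punctured cone $\Theta\times(0,\varepsilon)$, where the graph $\Theta$ has a horizontal vertex, a vertical vertex, and one edge between them for each print.

Put $\X^\circ=\X\setminus\Gamma z$. The orbihedron $[\Gamma\bs\X]$ is the union of $[\Gamma\bs\X^\circ]$ and $[A\bs B]$, glued along the ordinary space $\Theta\times(0,\varepsilon)$. A permutation $\sigma$ of $\bZ/n\bZ$ defines an isometry of $\Theta$ fixing both vertices, and hence an isometry of this punctured cone.

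\begin{Def}
Let $\Orb_\sigma$ be the orbihedron obtained by gluing $[\Gamma\bs\X^\circ]$ to $[A\bs B]$ along $\Theta\times(0,\varepsilon)$, the sector of print $d$ in the first piece being identified with the sector of print $\sigma(d)$ in the second.
\end{Def}

The underlying space of $\Orb_\sigma$ is still homeomorphic to $\Gamma\bs\X$, since $\sigma$ extends to the tip of the cone. What changes is the covering $K_{n,n}\to\Theta$ attached to that point. In the language of complexes of groups, we keep all the groups and change only the twisting elements at one vertex.

The orbihedron $\Orb_\sigma$ is compact and connected, and its local models are open subsets of $\X$. By Theorem~\ref{Th:dev} we can write
\[
\Orb_\sigma=[\Gamma'\bs\Y]
\]
with $\Y$ a CAT(0) space. We call $\Y$ the \textbf{replica} of $\X$ associated with $\sigma$. We fix a point $z'\in\Y$ above the tip of the cone. We identify its $\varepsilon$-ball with $B$, and its stabiliser in $\Gamma'$ with $A$.

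\begin{Prop}\label{Prop:replica}
For every permutation $\sigma$ the following hold.
\begin{enumerate}
\item $\Y$ is a building with the same type, order and vertex links as $\X$, and $\Gamma'$ is a lattice in $\Y$.
\item Some ball of radius $R$ in $\Y$ is isometric to a ball of radius $R$ in $\X$.
\item The normal closure of $A$ has finite index in $\Gamma'$.
\end{enumerate}
\end{Prop}

\begin{proof}
The elements of $\Gamma$ and the gluing map preserve chambers and types. So $\Y$ is made of copies of the chamber of $\X$, glued by type-preserving maps. Each vertex has a neighbourhood isomorphic to a neighbourhood of a vertex of the same type in $\X$, and Theorem~\ref{Th:Tits} applies. The action of $\Gamma'$ is proper and cocompact. It is faithful because the stabiliser $A$ of $z'$ acts faithfully on $B$. This proves the first item.

By (H5), some open ball $W$ of $\X$ of radius greater than $R$ lies in $\X^\circ$. The inclusion is an atlas from $W$ to $\Orb_\sigma$ with a single chart, which is open. Its developing map is therefore an open isometric embedding $W\to\Y$. For $R'$ less than the radius of $W$, closed balls of radius $R'$ are compact. So the image of the concentric open $R'$-ball is both open and closed in the corresponding open $R'$-ball of $\Y$, and is equal to it. This proves the second item.

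Let $\Pi^\circ$ be the fundamental group of $[\Gamma\bs\X^\circ]$. By van Kampen's theorem, each of $\Gamma$ and $\Gamma'$ is the pushout of a diagram $\Pi^\circ\leftarrow\pi_1(\Theta)\to A$. The left arrow is the same in both diagrams. Killing $A$, we get
\[
\Gamma'/\langle\!\langle A\rangle\!\rangle\ \simeq\ \Pi^\circ/\langle\!\langle\pi_1(\Theta)\rangle\!\rangle\ \simeq\ \Gamma/\langle\!\langle A\rangle\!\rangle.
\]
The group $G$ is simple, with trivial centre and $\bK$-rank two. By Margulis' normal subgroup theorem \cite[Chapter IV]{Mar}, every non-trivial normal subgroup of $\Gamma$ has finite index. So the last quotient is finite.
\end{proof}

\section{From the square complex to the replica}\label{sec:embedding}

Let $Y$ be a directed complete square complex, not necessarily connected, with squares $S_0,\dots,S_{m-1}$. Let $\xi$ be a marking of $Y$ in $\bZ/n\bZ$, so that $4m\leq n$. We construct a permutation $\sigma$ and an atlas from $Y$ to $\Orb_\sigma$.

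\subsection{Prints of corners}

By (H4), any two distinct half-edges at the image of $o$ in $F\bs T$ lie on an embedded cycle. Lifting two such cycles, we get geodesic segments $I$ and $J$ of $T$ that start at $o$, end in $Fo$, have no interior point in $Fo$, and whose initial and terminal half-edges have indices
\[
0\text{ and }1\quad\text{for }I,\qquad\qquad 0\text{ and }-2\quad\text{for }J.
\]
For $0\leq s<m$ consider the flat rectangle
\[
P_s=w^{4s}I\times J\ \subset\ T\times T.
\]
By (H3), it meets $\Gamma z$ exactly in its four corners. We metrise all the squares of $Y$ as copies of $I\times J$. Let $\varphi_s$ be the isometry from the square $S_s$ to $P_s$ that respects the horizontal and vertical orientations.

\begin{Def}
The \textbf{print} $\Print(\kappa)$ of a corner $\kappa$ of $S_s$ is the print of the chamber of $\X$ at the corresponding corner of $P_s$.
\end{Def}

\begin{Lmm}\label{Lmm:distinct}
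A corner of $Y$ is determined by its print.
\end{Lmm}

\begin{proof}
The segment $w^{4s}I$ has initial index $4s$ and terminal index $4s+1$. By Lemma~\ref{Lmm:print}, the four corners of $S_s$ have prints $4s$, $4s+1$, $4s+2$ and $4s+3$. All these values are distinct modulo $n$, since $4m\leq n$.
\end{proof}

Both $\Print$ and $\xi$ are thus injective on the corners of $Y$. We choose a permutation $\sigma$ of $\bZ/n\bZ$ such that
\begin{equation}\label{eq:sigma}
\sigma(\Print(\kappa))=\xi(\kappa)\qquad\text{for every corner }\kappa\text{ of }Y.
\end{equation}

\subsection{An atlas on the square complex}

Let $Y^\circ$ be the complement of the vertices in $Y$. The diagonals cut each square into four open triangles, one for each side. For an edge $e$, let $U_e$ be the union of the open edge $e$ and of the triangles whose side is glued to $e$. The sets $U_e$ are open and pairwise disjoint. Together with the open squares they cover $Y^\circ$.

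\begin{Lmm}\label{Lmm:atlas}
The maps $\varphi_s$, restricted to the open squares, belong to an atlas from $Y^\circ$ to $[\Gamma\bs\X^\circ]$. Its other charts are defined on the sets $U_e$. The chart on $U_e$ maps $e$ onto $I\times\{o\}$ if $e$ is horizontal, and onto $\{o\}\times J$ if $e$ is vertical, preserving orientations.
\end{Lmm}

\begin{proof}
Write $f_1o$ and $f_2o$ for the endpoints of $I$ and $J$, with $f_1,f_2\in F$. The bottom and top sides of $P_s$ are the images of $I\times\{o\}$ under
\[
a^{4s}\qquad\text{and}\qquad(1,f_2)\,a^{4s}.
\]
Its left and right sides are the images of $\{o\}\times J$ under
\[
1\qquad\text{and}\qquad(w^{4s}f_1w^{-4s},1).
\]
These four elements lie in $\Lambda$ and respect the orientations. For a side $b$ of $S_s$, call $g_b$ the corresponding one. Define $\psi_e:U_e\to\X^\circ$ to be $g_b^{-1}\varphi_s$ on the triangle of each side $b$ glued to $e$. These maps have a common extension to $e$.

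Let us check that $\psi_e$ is a local isometry. Assume that $e$ is horizontal, the other case being symmetric. For each side $b$ glued to $e$, we have $g_b^{-1}P_s=I\times J_b$, where the segment $J_b$ has $o$ as an endpoint. Let $j_b$ be the index of $J_b$ at $o$. Prints are $\Gamma$-invariant, so $-j_b$ is the print of the corner of $Y$ at the initial point of $b$. Distinct horizontal sides have distinct initial corners. By Lemma~\ref{Lmm:distinct}, the indices $j_b$ are therefore distinct, and the segments $J_b$ meet only at $o$. Hence $\psi_e$ identifies $U_e$, locally isometrically, with an open subset of $I\times\bigcup_bJ_b$. This product is convex in $T\times T$, hence in $\X$.

On the triangle of the side $b$ we take $g_b$ as the transition map from $\psi_e$ to $\varphi_s$. No point belongs to three distinct sets of the cover, so there is no cocycle condition to check.
\end{proof}

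So far we have not used $\sigma$. It is needed only at the vertices.

\begin{Prop}\label{Prop:atlas}
If $\sigma$ satisfies \eqref{eq:sigma}, the atlas of Lemma~\ref{Lmm:atlas} extends to an atlas from $Y$ to $\Orb_\sigma$. The chart at a vertex takes values in $B$, and sends each half-edge $e$ to the direction of the same kind with index $\xi(e)$.
\end{Prop}

\begin{proof}
Let $v$ be a vertex of $Y$. The rule in the statement is injective on the horizontal half-edges at $v$, and on the vertical ones. It thus embeds the link of $v$ in $K_{n,n}$ as a complete bipartite subgraph. Such an embedding preserves distances. Taking cones, we get an isometric embedding $\chi_v$ of the $\varepsilon$-ball about $v$ into $B$.

It remains to compare two maps from the punctured ball about $v$ to $\Theta\times(0,\varepsilon)$. The atlas of Lemma~\ref{Lmm:atlas} sends the sector at a corner $\kappa$ to the sector of print $\Print(\kappa)$ in $[\Gamma\bs\X^\circ]$. The chart $\chi_v$ sends it to the sector of print $\xi(\kappa)$ in $[A\bs B]$. Both maps are isometric on the sector and take its horizontal side to the horizontal side. By \eqref{eq:sigma} they agree in $\Orb_\sigma$.
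\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:embedding}]
Section~\ref{sec:arith} provides (H) for the given $R$, and Lemma~\ref{Lmm:marking} provides a marking of $Y$. Choose $\sigma$ as in \eqref{eq:sigma} and let $\Y$ be the associated replica. The first item of the theorem is Proposition~\ref{Prop:replica}. The second follows from Proposition~\ref{Prop:atlas} and Lemma~\ref{Lmm:develop}.
\end{proof}

\subsection{Images of the horizontal loops}

The homomorphism $\rho$ can be read from the marking. For an edge $e$ of $Y$, let $e^+$ and $e^-$ be its initial and terminal half-edges.

\begin{Lmm}\label{Lmm:formula}
There is an element $h\in\Gamma'$ with the following property. For every component $Y'$ of $Y$ having a single vertex, there is a homomorphism $\rho:\pi_1(Y')\to\Gamma'$ such that
\[
\rho(e)=a^{\xi(e^+)}\,h\,a^{-\xi(e^-)}\qquad\text{for every horizontal loop }e\text{ of }Y'.
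\]
\end{Lmm}

\begin{proof}
The group $\Gamma'$ acts simply transitively on the horizontal directions at the points of $\Gamma'z'$. Let $\theta$ be the horizontal direction of index $0$ at $z'$.

The interior of $I\times\{o\}$ lies in $\X^\circ$, so its inclusion is an atlas to $\Orb_\sigma$. Its developments form one $\Gamma'$-orbit of oriented segments in $\Y$, which begin and end with horizontal directions at points of $\Gamma'z'$. Exactly one of them, say $I'$, has initial direction $\theta$. We define $h$ by requiring that the direction of $I'$ at its endpoint be $h\theta$.

Normalise the developing map of $Y'$ so that, near a base vertex $\tilde v$, it is the chart of Proposition~\ref{Prop:atlas} with values in $B\subset\Y$. Let $\rho$ be the associated homomorphism, and let $\tilde e$ be the lift of $e$ starting at $\tilde v$. By Lemma~\ref{Lmm:atlas}, the image of $\tilde e$ is a translate of $I'$. Its initial direction is $a^{\xi(e^+)}\theta$, so its direction at the endpoint is $a^{\xi(e^+)}h\theta$. On the other hand, the deck transformation $e$ sends the half-edge $e^-$ at $\tilde v$ to the terminal half-edge of $\tilde e$. By equivariance,
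\[
\rho(e)\,a^{\xi(e^-)}\theta=a^{\xi(e^+)}h\,\theta.
\]
The stabiliser of $\theta$ is trivial, and the formula follows.
\end{proof}

\section{Application to finite quotients}\label{sec:application}

\subsection{Torsion in the finite residual}

Let $Y_1$ be obtained from the complex $Y_0$ of Example~\ref{Ex:Aleshin} by adding two horizontal loops $x',y'$ and six squares, given by \eqref{eq:Aleshin} with $x',y'$ in place of $x,y$. It is a directed complete square complex with one vertex and twelve squares. The next lemma is Wise's doubling argument \cite{Wise}. We include it because we need the precise element.

\begin{Lmm}[Wise]\label{Lmm:Wise}
The element $\delta=y^{-1}x\,x'^{-1}y'$ lies in the finite residual of $\pi_1(Y_1)$.
\end{Lmm}

\begin{proof}
Fix a finite quotient of $\pi_1(Y_1)$. The free group on $v_1,v_2,v_3$ acts faithfully on the positive words in $x,y$. So some vertical word $v$ is trivial in the quotient and moves a positive word. Take a shortest such positive word, and let $u$ be obtained from it by deleting the last letter. Then $vu=uv'$, where the vertical word $v'$ exchanges the letters $x$ and $y$. Being conjugate to $v$, the element $v'$ is trivial in the quotient.

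The relations \eqref{eq:Aleshin} give $v'x=yv''$ for a vertical word $v''$. The same computation with primed letters gives $v'x'=y'v''$. In the quotient we obtain $y^{-1}x=v''=y'^{-1}x'$, so $\delta$ is trivial there.
\end{proof}

\begin{Prop}\label{Prop:torsion}
If $n\geq108$, there is a permutation $\sigma$ for which the finite residual of $\Gamma'$ contains $A$.
\end{Prop}

\begin{proof}
Let $Y$ be the disjoint union of two copies of $Y_1$. Each copy has eight horizontal and six vertical half-edges. In the first copy, give the horizontal half-edges the values $0,\dots,7$, with $7$ on the terminal half-edge of $y'$. In the second copy use the same values, except that $7$ is replaced by $8$. Give the twelve vertical half-edges of $Y$ the values $0,-9,\dots,-99$. The corners receive distinct values between $0$ and $107$, so this is a marking. Choose $\sigma$ as in \eqref{eq:sigma}.

Lemma~\ref{Lmm:formula} gives two homomorphisms $\rho_1,\rho_2:\pi_1(Y_1)\to\Gamma'$. They agree on $x$, $y$ and $x'$, while $\rho_2(y')=\rho_1(y')a^{-1}$. Hence
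\[
a=\rho_2(\delta)^{-1}\rho_1(\delta).
\]
Homomorphisms map finite residuals into finite residuals, and Lemma~\ref{Lmm:Wise} concludes.
\end{proof}

\subsection{Infinitely many lattices}

\begin{proof}[Proof of Theorem~\ref{Th:lattices}]
Let $\bK$ be a finite extension of $\bQ_p$ with residue field $\bF_q$, and let $\X$ be the building of Theorem~\ref{Th:embedding} of the chosen type. For each integer $R\geq1$ we produce a non-residually finite lattice $\Gamma_R$ in a replica $\Y_R$ that shares a ball of radius $R$ with $\X$.

For the first item, apply Theorem~\ref{Th:embedding} to the complex $Y_0$, which has six squares. This is possible as soon as $q+1\geq24$. The resulting lattice $\Gamma_R$ contains $\pi_1(Y_0)$, so it is not residually finite.

For the second item, take $\sigma$ as in Proposition~\ref{Prop:torsion}, and let $\Gamma_R$ be the normal closure of $A$ in $\Gamma'$. By Proposition~\ref{Prop:replica} it has finite index in $\Gamma'$, so it is a lattice. It is contained in the finite residual of $\Gamma'$. Any subgroup of finite index of $\Gamma_R$ has finite index in $\Gamma'$, and therefore equals $\Gamma_R$. Finally, $\Gamma_R$ contains the element $a$, of order $q+1$.

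In either case, assume that the buildings $\Y_R$ fall into finitely many isomorphism classes. Then one of them, say $\Y_{R_0}$, contains balls of arbitrarily large radius that are isometric to balls of $\X$. Both buildings have cocompact automorphism groups, so we may take the centres of these balls in fixed compact sets. By the Arzel\`a--Ascoli theorem, $\Y_{R_0}$ is isometric to $\X$. Then $\Gamma_{R_0}$ is residually finite by Lemma~\ref{Lmm:BTRF}, a contradiction.

So infinitely many of the $\Y_R$ are pairwise non-isomorphic. By Theorem~\ref{Th:KW} and the \v{S}varc--Milnor lemma, the corresponding lattices are pairwise non-quasi-isometric.
\end{proof}

\section{Conclusion and open problems}

Non-residually finite lattices exist in two of the three irreducible types of dimension two, and in both they can be obtained from arithmetic lattices by changing one vertex of the quotient. A similar regluing makes sense in type $\tA$, at a vertex stabilised by a Singer cycle. However, these buildings contain no isometrically embedded product of two thick trees, so another obstruction to finite quotients would be needed.

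\begin{Q}
Can regluing one vertex in an arithmetic quotient of type $\tA$ produce a non-residually finite lattice?
\end{Q}

We chose $\sigma$ to fit a given square complex, whereas Proposition~\ref{Prop:replica} holds for every permutation. An affine permutation of $\bZ/n\bZ$ lifts to $B$ and gives back $\X$. The other permutations form a natural test for the expectation that exotic lattices are never residually finite.

\begin{Q}
Is $\Gamma'$ non-residually finite whenever the replica $\Y$ is not isomorphic to $\X$?
\end{Q}

When $q=2$ every permutation of $\bZ/3\bZ$ is affine, so our regluing changes nothing.

\begin{Q}
Is there a non-residually finite lattice of type $\tG$ and order $2$?
\end{Q}

\section*{Index of notation}
\addcontentsline{toc}{section}{Index of notation}
\begin{description}
\item[$A$, $a$] The stabiliser of $z$ in $\Gamma$ and its generator $(w,w)$.
\item[$B$] The ball of radius $\varepsilon$ about $z$, also seen as the ball about $z'$.
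\item[$F$] A group acting freely and cocompactly on $T$, normalised by $w$.
\item[$\Gamma$, $\Gamma'$] The arithmetic lattice in $\X$ and the new lattice in $\Y$.
\item[$I$, $J$, $P_s$] The two segments of $T$ and the rectangles $w^{4s}I\times J$.
\item[$\Lambda$] The subgroup $(F\times F)\rtimes A$ of $\Gamma$.
\item[$n$] The integer $q+1$.
\item[$\Print$] The print of a chamber (Definition~\ref{Def:print}) or of a corner of $Y$.
\item[$\Orb_\sigma$] The orbihedron reglued along the permutation $\sigma$ (Section~\ref{sec:replica}).
\item[$T$, $o$, $w$] The $n$-regular tree, its base vertex and a rotation of order $n$ about it.
\item[$\X$, $\Y$] The Bruhat--Tits building and its replica.
\item[$Y$, $\xi$] A directed complete square complex and a marking of it.
\item[$z$, $z'$] The right vertex $(o,o)$ of $\X$ and its counterpart in $\Y$.
\end{description}

\end{document}
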